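\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cG}{\mathscr G}
\newcommand{\cM}{\mathscr M}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bX}{\mathbf X}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\ad}{_{\mathrm{ad}}}
\newcommand{\Gt}{\widetilde G}
\newcommand{\Ht}{\widetilde H}
\newcommand{\Lt}{\widetilde L}
\newcommand{\Tt}{\widetilde T}
\newcommand{\fgt}{\widetilde{\mathfrak g}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
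\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem*{restateone}{Theorem 1}
\newtheorem*{restatetwo}{Theorem 2}
\newtheorem*{restatethree}{Theorem 3}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem*{note}{Note}

\title[On Behrend's conjecture]{On Behrend's conjecture and torsion primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth, projective curve over an algebraically closed field of characteristic $p>0$, and let $\cG$ be a reductive group scheme over $X$. Behrend conjectured that the canonical parabolic subgroup $\cP$ of $\cG$ satisfies $H^0(X,\Lie\cG/\Lie\cP)=0$. We show that this holds for all group schemes of a given type if and only if $X$ has genus at most $1$ or $p$ is not a torsion prime of the root system. The same condition decides whether canonical parabolic subgroups are always rational over imperfect fields. In particular, the conjecture is true in every good characteristic, and it fails in characteristics $2$, $3$, and $5$ on every curve of genus at least $2$.
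\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We fix an algebraically closed field $k$ of characteristic $p>0$, a smooth, connected, projective curve $X$ over $k$ of genus $g$, and a connected, reductive $k$-group $G$. Our results concern arbitrary forms $\cG$ of $G$ over $X$. On a first reading, one may take $\cG$ to be the automorphism group scheme of a principal $G$-bundle.

Behrend \cite[Theorem 7.3]{Be} showed that $\cG$ has a canonical parabolic subgroup $\cP$, which generalizes the Harder--Narasimhan filtration of a vector bundle. Since $\cP$ is unique, it descends along separable field extensions. To descend it along inseparable ones, one wants to know that it has no infinitesimal deformations. This led Behrend to conjecture \cite[Conjecture 7.6]{Be} that
\[
H^0(X,\Lie\cG/\Lie\cP)=0.
\]

The analogous statement in characteristic $0$ holds because bundles associated to semistable bundles are semistable. That fails in characteristic $p$, but enough of it survives for large $p$ to prove the conjecture there; see Mehta and Subramanian \cite{MS} and Biswas and Holla \cite{BH}. The best bounds that we know are those of Heinloth \cite{He}. He proved the conjecture for the classical groups, apart from the orthogonal groups in characteristic $2$, and for the exceptional groups above certain bounds on $p$. For each of $\mathsf F_4$, $\mathsf E_6$, $\mathsf E_7$, and $\mathsf E_8$, those bounds leave out some good primes. Heinloth also found a counterexample for $\mathsf G_2$ in characteristic $2$, and Pauly \cite{Pa} found counterexamples for $\SO_n$ with $n\ge7$, again in characteristic $2$. We know of no earlier counterexample in odd characteristic.

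We close the gap between these results. Theorem \ref{thm:vanishing} proves the conjecture whenever $p$ is not a torsion prime of the root system of $G$. Theorem \ref{thm:failure} disproves it at every torsion prime, on every curve of genus at least $2$. Theorem \ref{thm:rational} shows that the rationality question behind the conjecture has the same answer. Thus, for example, when $g\ge2$ the conjecture holds in type $\mathsf E_8$ exactly for $p\ge7$, and in types $\mathsf F_4$, $\mathsf E_6$, and $\mathsf E_7$ exactly for $p\ge5$.

Our approach has a parallel in the work of Adler, Lansky, and Spice \cite{ALS} on groups of automorphisms of reductive groups. They consider a group that preserves a Borel--torus pair over an algebraic closure, and ask whether it preserves one over a separable closure. By \cite[Theorem 2(2)]{ALS}, the answer is controlled by the smoothness of the fixed-point group. If that group is smooth enough, then it has a rational maximal torus that stays maximal geometrically, and a cocharacter of that torus defines the desired subgroup. If not, then its infinitesimal part obstructs descent.

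A similar pattern appears over the imperfect field $k(X)$, with the stabilizer of a section of $\Lie\cG/\Lie\cP$ in the role of the fixed-point group. In good characteristic the stabilizer is smooth, and one of its maximal tori yields a separably defined parabolic subgroup that contradicts semistability. At torsion primes we write down sections explicitly, using the Cartier operator. We do this for $\mathsf D_4$, $\mathsf E_6$, and $\mathsf E_8$, and reach $\mathsf B_3$, $\mathsf G_2$, and $\mathsf F_4$ by taking fixed points. For the last step we use \cite[Theorem 1]{ALS}, which allows the order of the acting group to be divisible by $p$.

Two other sources are essential. Turning a rational instability flag into a degree inequality is the method of Ramanan and Ramanathan \cite{RR}. For nilpotent elements, the use of a maximal torus to descend an optimal cocharacter is due to McNinch \cite{Mc}, and rests on a theorem of Premet \cite{Pr}. We claim no novelty for the positive results in classical types or in genus at most $1$, or for the fact that the conjecture can fail in characteristic $2$. We include these cases so that the classification is proved in one place.

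Section \ref{sec:notation} collects notation and the results that we quote, and \S\ref{sec:main} states the theorems. In \S\ref{sec:generalities} we restate the conjecture in terms of bundles for Levi subgroups. Section \ref{sec:smooth} treats good primes, and \S\ref{sec:small} treats type $\mathsf A$ and the bad primes that are not torsion primes. Together they give Theorem \ref{thm:vanishing} in \S\ref{sec:proof1}. The counterexamples are built in \S\ref{sec:forms}, and Theorems \ref{thm:failure} and \ref{thm:rational} are deduced in \S\S\ref{sec:proof2} and \ref{sec:proof3}.

\section{Notation and recollections}\label{sec:notation}

Stabilizers, centralizers, and fixed-point groups are always scheme-theoretic.

\subsection{Root systems and groups}\label{subsec:groups}

Choose a Borel--torus pair $(B,T)$ in $G$, and put $\fg=\Lie G$. Standard parabolic and Levi subgroups are taken with respect to $(B,T)$. For a connected, reductive group $H$, we write $Z_H$ for its maximal central torus and $H\ad$ for its adjoint group. A \emph{central quotient} is a surjective homomorphism of connected, reductive groups with central kernel.

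If $\tau$ is a cocharacter of $H$ and $V$ is an $H$-module, then $V(\tau,i)$ is the weight-$i$ space of $\tau$. We write $P_H(\tau)$ for the parabolic subgroup with Lie algebra $\bigoplus_{i\ge0}\Lie(H)(\tau,i)$, and $C_H(\tau)$ for its Levi component.

Let $L$ be a standard Levi subgroup of $G$, with standard parabolic subgroup $P$. As an $L$-module, $\fg$ is the sum of $\fp=\Lie P$ and the Lie algebra $\fu_L^-$ of the unipotent radical of the opposite parabolic subgroup. The latter is a sum of weight spaces $\fg_\chi$ for nonzero characters $\chi$ of $Z_L$. It does not change when $G$ is replaced by $G\ad$.

The \emph{torsion primes} of an irreducible root system are the primes that divide a coefficient of the coroot of the highest root, written in terms of the simple coroots \cite{St2}. They are as follows.
\[
\begin{array}{c|c|c|c|c}
\text{type}&\mathsf A_n,\ \mathsf C_n&\mathsf B_n\ (n\ge3),\ \mathsf D_n\ (n\ge4),\ \mathsf G_2&\mathsf F_4,\ \mathsf E_6,\ \mathsf E_7&\mathsf E_8\\\hline
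\text{primes}&\text{none}&2&2,3&2,3,5
\end{array}
\]
We call $p$ a \emph{torsion prime for $G$} if it is one for some irreducible component of the root system. The fundamental group of $G$ plays no role in this definition. The only bad primes that are not torsion primes are $2$ in type $\mathsf C_n$, $n\ge2$ (which includes $\mathsf B_2$), and $3$ in type $\mathsf G_2$.

\subsection{Bundles and canonical parabolic subgroups}\label{subsec:bundles}

If $E$ is a principal $H$-bundle on $X$ and $V$ is an $H$-module, then $E(V)$ is the associated vector bundle. In particular, each character $\theta$ of $H$ gives a line bundle $E(\theta)$. We extend $\theta\mapsto\deg E(\theta)$ linearly to rational characters.

Suppose that $H$ is connected and reductive. The \emph{slope} of $E$ is the element $\mu(E)$ of $\bX_*(Z_H)\otimes\Q$ such that $\langle\theta,\mu(E)\rangle=\deg E(\theta)$ for all $\theta\in\bX^*(H)$. If $Z_H$ acts on $V$ through a single character $\chi$, then the vector bundle $E(V)$ has slope $\langle\chi,\mu(E)\rangle$.

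The bundle $E$ is \emph{semistable} if $\deg E_Q(\theta)\le0$ whenever $E_Q$ is a reduction of $E$ to a parabolic subgroup $Q$, and $\theta$ is a rational character of $Q$ that is trivial on $Z_H$ and dominant for $Q$. Here ``dominant'' means that $\langle\theta,\beta^\vee\rangle\ge0$ for every root $\beta$ of $Q$. See \cite[Lemma 2.1]{Ra}.

A \emph{form} of $G$ over $X$ is a reductive group scheme whose geometric fibers are isomorphic to base changes of $G$. We use the following standard facts.

\begin{enumerate}[label=(F\arabic*), ref=F\arabic*]
\item\label{F:canonical}
Every form $\cG$ has a unique canonical parabolic subgroup $\cP$ \cite[Theorem 7.3]{Be}. Both $\cP$ and the bundle $\Lie\cG/\Lie\cP$ are determined by $\cG\ad$, compatibly with products. If $\cG$ is the twist of $G$ by a $G$-bundle, then its parabolic subgroups correspond to reductions $E_P$ to standard parabolic subgroups $P$. Such a reduction is canonical exactly when the induced bundle $E$ for the Levi quotient $L$ is semistable and $\langle\alpha,\mu(E)\rangle>0$ for every simple root $\alpha$ outside $L$. (See also \cite{BH}.)
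\item\label{F:pullback}
Canonical parabolic subgroups are compatible with pullback along finite, separable covers of $X$ \cite[Corollary 7.4]{Be}, and with extension of the algebraically closed ground field. In particular, these operations preserve semistability.
\item\label{F:central}
If $H\to H'$ is a central quotient, then an $H$-bundle is semistable exactly when the induced $H'$-bundle is. If the kernel is a torus, then every $H'$-bundle lifts to an $H$-bundle, since $H^2(X,\Gm)$ vanishes.
\end{enumerate}

\begin{conj}[{Behrend \cite[Conjecture 7.6]{Be}}]\label{conj:behrend}
If $\cP$ is the canonical parabolic subgroup of $\cG$, then $H^0(X,\Lie\cG/\Lie\cP)=0$.
\end{conj}

\subsection{Nilpotent elements and instability}

Fix a Weyl-invariant, positive definite form $(\cdot,\cdot)$ on $\bX_*(T)\otimes\Q$. By conjugation it gives a norm on all cocharacters of $G$. Let $\Omega$ be an algebraically closed field containing $k$, and $e$ a nonzero nilpotent element of $\fg\otimes_k\Omega$. Write $m(e,\tau)$ for the least weight of $\tau$ that occurs in $e$. A nontrivial cocharacter $\tau$ of $G_\Omega$ is \emph{optimal} for $e$ if it maximizes $m(e,\tau)/\|\tau\|$ \cite{Ke}.

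\begin{thm}\label{thm:nilpotent}
Suppose that $G$ is simple and not of type $\mathsf A$, and that $p$ is good for $G$. Let $e$ be as above.
\begin{enumerate}[label=(\alph*), ref=\alph*]
\item\label{nil:smooth}
The centralizer of $e$ in $G_\Omega$ is smooth.
\item\label{nil:premet}
There is a cocharacter $\tau$ that is optimal for $e$ and acts on $e$ with weight $2$.
\item\label{nil:kn}
Suppose that such a $\tau$ lies in $\bX_*(T)$. Then there are a homogeneous polynomial $f$ of positive degree on the $k$-vector space $\fg(\tau,2)$, and a character $\theta$ of $C_G(\tau)$, such that
\[
f(e)\ne0\quad\text{and}\quad f(\Ad(m)v)=\theta(m)f(v)
\]
for all $m\in C_G(\tau)$ and $v\in\fg(\tau,2)$. As a linear form on $\bX_*(T)$, the character $\theta$ is a positive multiple of $(\tau,\cdot)$.
\end{enumerate}
\end{thm}

Under these hypotheses $p$ is very good, so (\ref{nil:smooth}) is a case of \cite[Theorem 1.2]{BMRT}. Part (\ref{nil:premet}) is Premet's theorem \cite[Theorems 2.3 and 2.7]{Pr}.

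Part (\ref{nil:kn}) follows from the Kirwan--Ness criterion, which holds in every characteristic; see \cite[Proposition 1.12]{RR} or \cite{Ts}. Let $C^\perp$ be the connected, reductive subgroup of $C_G(\tau)$ that contains the derived group and whose cocharacters in $T$ are those orthogonal to $\tau$. The criterion says that $e$ is semistable for the action of $C^\perp$ on $\fg(\tau,2)$. So some homogeneous $C^\perp$-invariant $f$ of degree $d>0$ is nonzero at $e$. Invariants commute with field extension, so $f$ can be taken over $k$. Since $C_G(\tau)=C^\perp\cdot\tau(\Gm)$, the polynomial $f$ transforms by the character $\theta$ that is trivial on $C^\perp$ and satisfies $\langle\theta,\tau\rangle=2d$.

\subsection{Frobenius direct images}\label{subsec:frob}

Write $F\colon X\to X$ for the absolute Frobenius morphism and $\omega$ for the canonical bundle. For a line bundle $\cA$, comparing Euler characteristics shows that the rank-$p$ bundle $F_*\cA$ has slope
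\begin{equation}\label{eq:slope}
\frac{\deg\cA+(p-1)(g-1)}p.
\end{equation}
If $g\ge2$, then $F_*\cA$ is stable \cite[Proposition 1.2]{LP}.

Let $\cB\subset F_*\omega$ be the image of $d\colon F_*\cO\to F_*\omega$, the bundle of locally exact differentials. It has rank $p-1$ and slope $g-1$, and it is semistable when $g\ge2$; see \cite[Th\'eor\`eme 4.1.1]{Ray} and \cite{Jo}. The Cartier operator is a surjective, $\cO$-linear map $\Car\colon F_*\omega\to\omega$.

\section{Statements of the main theorems}\label{sec:main}

All three theorems use the following notation.

\begin{notation}\label{notn:main}
The field $k$ is algebraically closed of characteristic $p>0$, the curve $X$ is smooth, connected, and projective of genus $g$ over $k$, and $G$ is a connected, reductive $k$-group.
\end{notation}

Theorems \ref{thm:vanishing} and \ref{thm:failure} have complementary hypotheses, so together they decide Conjecture \ref{conj:behrend} for every pair $(G,X)$. Theorem \ref{thm:rational} adds that, when the conjecture fails, the rationality that it was meant to guarantee fails as well.

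\begin{mainthm}\label{thm:vanishing}
Let $k$, $X$, and $G$ be as in Notation \ref{notn:main}. Suppose that $p$ is not a torsion prime for $G$, or that $g\le1$. Then Conjecture \ref{conj:behrend} holds for every form of $G$ over $X$.
\end{mainthm}

\begin{mainthm}\label{thm:failure}
Let $k$, $X$, and $G$ be as in Notation \ref{notn:main}. Suppose that $p$ is a torsion prime for $G$ and that $g\ge2$.
\begin{enumerate}[label=(\arabic*), ref=\arabic*]
\item\label{fail:form}
Conjecture \ref{conj:behrend} fails for the twist of $G$ by some $G\ad$-bundle on $X$.
\item\label{fail:bundle}
It fails for the twist of $G$ by some $G$-bundle on a finite, separable cover of $X$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:rational}
Let $k$, $X$, and $G$ be as in Notation \ref{notn:main}. The following are equivalent.
\begin{enumerate}[label=(\alph*), ref=\alph*]
\item\label{rat:prime}
The prime $p$ is not a torsion prime for $G$, or $g\le1$.
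\item\label{rat:conj}
Conjecture \ref{conj:behrend} holds for every form of $G$ over $X$.
\item\label{rat:descent}
For every field extension $k'/k$ and every form $\cG$ of $G$ over $X_{k'}$, the canonical parabolic subgroup of $\cG$ over an algebraic closure of $k'$ is defined over $k'$.
\end{enumerate}
\end{mainthm}

\begin{rem}
The proof that (\ref{rat:prime}) implies (\ref{rat:descent}) does not use that the curve comes from $k$. It applies to any smooth, projective, geometrically connected curve over any field of characteristic $p$.
\end{rem}

\section{Generalities}\label{sec:generalities}

\subsection{Reduction to Levi subgroups}

A counterexample to the conjecture can always be recorded on a Levi subgroup. We give such records a name.

\begin{defn}\label{defn:witness}
A \emph{witness} for $G$ over $X$ is a pair $(L,E)$, where $L$ is a standard Levi subgroup of $G$ and $E$ is a semistable $L$-bundle on $X$, such that
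\begin{itemize}
\item $\langle\alpha,\mu(E)\rangle>0$ for every simple root $\alpha$ outside $L$, and
\item $H^0(X,E(\fu_L^-))$ is nonzero.
\end{itemize}
\end{defn}

For a witness $(L,E)$, every weight $\chi$ of $Z_L$ on $\fu_L^-$ satisfies $\langle\chi,\mu(E)\rangle<0$. Thus some bundle $E(\fg_\chi)$ has negative slope and a nonzero section.

\begin{lem}\label{lem:witness}\hfill
\begin{enumerate}[label=(\alph*), ref=\alph*]
\item\label{wit:to}
Let $(L,E)$ be a witness for $G\ad$, and let $\cG$ be the twist of $G$ by $E$. Then the canonical parabolic subgroup $\cP$ of $\cG$ satisfies $\Lie\cG=\Lie\cP\oplus E(\fu_L^-)$. In particular, Conjecture \ref{conj:behrend} fails for $\cG$.
\item\label{wit:from}
If Conjecture \ref{conj:behrend} fails for some form of $G$ over $X$, then some simple factor of $G\ad$ has a witness over a connected, finite, \'etale cover of $X$.
\end{enumerate}
\end{lem}

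\begin{proof}
In (\ref{wit:to}), the twist by $E$ of the standard parabolic subgroup attached to $L$ is canonical by (\ref{F:canonical}). The decomposition of $\Lie\cG$ is the twist of $\fg=\fp\oplus\fu_L^-$.

For (\ref{wit:from}), there is a connected, finite, \'etale cover of $X$ over which $\cG\ad$ is an inner form. By (\ref{F:pullback}), the conjecture still fails there. By (\ref{F:canonical}), it then fails for the twist of some simple factor $G_1$ of $G\ad$ by a $G_1$-bundle. Let $E_P$ be the canonical reduction of that bundle, and $E$ the induced bundle for the Levi quotient $L$. The $P$-module $\Lie(G_1)/\fp$ has a filtration whose associated graded module is $\fu_L^-$, with trivial action of the unipotent radical. A nonzero section of $E_P(\Lie(G_1)/\fp)$ therefore gives a nonzero section of $E(\fu_L^-)$.
\end{proof}

\subsection{Enlarging the group}

Lemma \ref{lem:enlarge} will reduce Theorem \ref{thm:failure} to six Dynkin diagrams.

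\begin{lem}\label{lem:enlarge}\hfill
\begin{enumerate}[label=(\alph*), ref=\alph*]
\item\label{enl:ad}
If $G$ has a witness over $X$, then so does $G\ad$.
\item\label{enl:levi}
Suppose that $G$ is adjoint, and let $M$ be a standard Levi subgroup of $G$. If $M\ad$ has a witness over $X$, then so does $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (\ref{enl:ad}) follows from (\ref{F:central}).

For (\ref{enl:levi}), let $(L_1,E_1)$ be a witness for $M\ad$, and let $L$ be the preimage of $L_1$ in $M$. Since $G$ is adjoint, the center of $M$ is the torus $Z_M$. By (\ref{F:central}), $E_1$ lifts to a semistable $L$-bundle $E$.

Choose $\lambda\in\bX_*(Z_M)$ that is positive on all simple roots outside $M$. Twisting $E$ by $\lambda(\cN)$, for a line bundle $\cN$, adds $(\deg\cN)\lambda$ to its slope and does not change the induced $L_1$-bundle. When $\deg\cN$ is large, the new slope is positive on every simple root outside $L$. Finally, $\fu_{L_1}^-$ is a direct summand of $\fu_L^-$, so the bundle associated to $\fu_L^-$ has a nonzero section.
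\end{proof}

\section{Smoothness and rationality of optimal cocharacters}\label{sec:smooth}

In this section $G$ is simple and not of type $\mathsf A$, and $p$ is good for $G$.

The proof of Proposition \ref{prop:rational} has the same steps as the passage from smoothness to rationality in \cite[Theorem 2(2)]{ALS}. Without the torus $Z$, the statement is due to McNinch \cite[Theorem 26]{Mc}.

\begin{prop}\label{prop:rational}
Let $K$ be a separably closed field containing $k$, with algebraic closure $\Omega$. Let $Z$ be a subtorus of $T$, and let $e$ be a nonzero element of $\fg\otimes_kK$ on which $Z$ acts through a nonzero character $\chi$. Then there is a cocharacter $\tau$ of $C_G(Z)_K$, defined over $K$, that acts on $e$ with weight $2$ and is optimal for $e$ over $\Omega$.
\end{prop}

\begin{proof}
Since $\chi$ is nonzero, $e$ is nilpotent. Let $N$ be the stabilizer in $G_K$ of the line through $e$. Its action on that line is a character $N\to\Gm$. This character is surjective, because $N$ contains $Z_K$. Its kernel is the centralizer of $e$, which is smooth by Theorem \ref{thm:nilpotent}(\ref{nil:smooth}). Hence $N$ is smooth.

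The fixed-point group $C_N(Z_K)$ of a torus in a smooth group is smooth \cite[Proposition A.8.10(2)]{CGP}. It therefore contains a $K$-torus $S$ such that $S_\Omega$ is a maximal torus of $C_N(Z_K)_\Omega$ \cite[Theorem 18.2]{Bo}. Some maximal torus of $N_\Omega$ contains $Z_\Omega$, so $S_\Omega$ is also maximal in $N_\Omega$.

Let $\tau_0$ be a cocharacter over $\Omega$ as in Theorem \ref{thm:nilpotent}(\ref{nil:premet}). Its image lies in $N_\Omega$, so some $N(\Omega)$-conjugate $\tau$ of $\tau_0$ takes values in $S_\Omega$. Elements of $N(\Omega)$ only rescale $e$, so $\tau$ is still optimal for $e$ and acts on it with weight $2$. Since $K$ is separably closed, $S$ is split, and so $\tau$ is defined over $K$.
\end{proof}

We now combine this with the degree estimate of Ramanan and Ramanathan \cite[\S3]{RR}.

\begin{prop}\label{prop:vanishing}
Let $L$ be a standard Levi subgroup of $G$, and let $E$ be a semistable $L$-bundle on $X$. If $\chi$ is a character of $Z_L$ with $\langle\chi,\mu(E)\rangle<0$, then $H^0(X,E(\fg_\chi))=0$.
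\end{prop}

\begin{note}
We do not assert that $E(\fg_\chi)$ is semistable.
\end{note}

\begin{proof}
Put $V=\fg_\chi$, and suppose that $s$ is a nonzero section of $E(V)$. Let $K$ be a separable closure of $k(X)$. A trivialization of $E$ over $K$ turns $s$ into a nonzero element $e$ of $V\otimes_kK$.

Apply Proposition \ref{prop:rational} with $Z=Z_L$. Since $C_G(Z_L)=L$, it gives a cocharacter $\tau$ of $L_K$. The maximal tori of $L_K$ are conjugate under $L(K)$, so after changing the trivialization we have $\tau\in\bX_*(T)$. The trivialization is defined over a finite, separable extension of $k(X)$. Replace $X$ by the corresponding cover. By (\ref{F:pullback}), $E$ remains semistable, and its slope is multiplied by the degree of the cover.

Put $Q=P_L(\tau)$. The trivialization gives a reduction of $E$ to $Q$ at the generic point. Since $L/Q$ is projective, this extends to a reduction $E_Q$ over $X$. For each $j$, the subspace $V_{\ge j}=\bigoplus_{i\ge j}V(\tau,i)$ is stable under $Q$. The section $s$ lies in the subbundle $E_Q(V_{\ge2})$, because it does so generically.

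Let $f$ and $\theta$ be as in Theorem \ref{thm:nilpotent}(\ref{nil:kn}), and let $d>0$ be the degree of $f$. The group $Q$ acts on $V_{\ge2}/V_{\ge3}\cong V(\tau,2)$ through its Levi quotient $C_L(\tau)$, which is contained in $C_G(\tau)$. Regard $\theta$ as a character of $Q$ by means of this quotient. Then $f$ defines a $Q$-equivariant morphism from $V_{\ge2}$ to the one-dimensional module $\theta$. Thus $f(s)$ is a regular section of $E_Q(\theta)$, and it is nonzero because $f(e)\ne0$. Hence
\begin{equation}\label{eq:nonneg}
\deg E_Q(\theta)\ge0.
\end{equation}

On the other hand, $Z_L$ acts on $e$ through $\chi$, and $f(e)\ne0$, so $\theta$ restricts to $d\chi$ on $Z_L$. Write $\theta=\theta_0+\theta_1$, where $\theta_1$ is the rational character of $L$ that restricts to $d\chi$ on $Z_L$. Then $\theta_0$ is trivial on $Z_L$. For every root $\beta$ of $L$, the number $\langle\theta_0,\beta^\vee\rangle=\langle\theta,\beta^\vee\rangle$ is a positive multiple of $(\tau,\beta^\vee)$, and so has the same sign as $\langle\beta,\tau\rangle$. Thus $\theta_0$ is dominant for $Q$, and semistability gives $\deg E_Q(\theta_0)\le0$. Therefore
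\[
\deg E_Q(\theta)\le\deg E(\theta_1)=d\,\langle\chi,\mu(E)\rangle<0,
\]
which contradicts \eqref{eq:nonneg}.
\end{proof}

\section{Linear groups, symplectic groups, and $\mathsf G_2$}\label{sec:small}

Three cases of Theorem \ref{thm:vanishing} fall outside \S\ref{sec:smooth}: type $\mathsf A$, type $\mathsf C$ with $p=2$, and type $\mathsf G_2$ with $p=3$. In each we use only that a nonzero map $W\to W'$ of semistable vector bundles forces $\mu(W)\le\mu(W')$. Lemma \ref{lem:AC} is known \cite{He}.

\begin{lem}\label{lem:AC}
An adjoint, simple group of type $\mathsf A$ or $\mathsf C$ has no witness.
\end{lem}

\begin{proof}
By (\ref{F:central}), a witness lifts to a witness $(L,E)$ for $\GL_n$ or $\GSp_{2n}$. Let $V=\bigoplus_aV_a$ be the decomposition of the defining representation into weight spaces for $Z_L$. We claim that each $E(V_a)$ is a semistable vector bundle.

Up to a twist by a character, $V_a$ is the defining representation, or its dual, of a factor $\GL_m$ or $\GSp_{2m}$ of $L$. The claim is clear for a factor $\GL_m$. For a factor $\GSp_{2m}$, put $W=E(V_a)$. It carries a nondegenerate, alternating form with values in a line bundle $\cN$ of degree $2\mu(W)$. Suppose that the maximal destabilizing subbundle $W'$ satisfies $\mu(W')>\mu(W)$. Then $\mu(W')>\mu(W'^*\otimes\cN)$, so the map $W'\to W'^*\otimes\cN$ given by the form vanishes. Thus $W'$ is an isotropic subbundle of slope greater than $\mu(W)$, contrary to the semistability of $E$. This proves the claim.

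Now $\fg_\chi$ embeds in $\bigoplus_{b-a=\chi}\Hom(V_a,V_b)$. If $\langle\chi,\mu(E)\rangle<0$, then $\mu(E(V_b))<\mu(E(V_a))$ in each summand. So $E(\fg_\chi)$ has no nonzero section.
\end{proof}

\begin{lem}\label{lem:G2}
If $p$ is odd, then the group of type $\mathsf G_2$ has no witness.
\end{lem}

\begin{proof}
Suppose that $(L,E)$ is a witness, and that $E(\fg_\chi)$ has negative slope and a nonzero section. Then $\fg_\chi$ has dimension greater than $1$, so $L$ is not $T$. Hence $L$ is isomorphic to $\GL_2$, and $E$ corresponds to a semistable bundle $W$ of rank $2$.

Let $\beta$ be the simple root of $L$. The weights of $\fg_\chi$ form a $\beta$-string with $2$ or $4$ elements. In the first case $E(\fg_\chi)$ is a twist of $W$ by a line bundle. It is then semistable, which is impossible.

In the second case, let $\alpha$ be the lowest root of the string. In a Chevalley basis we have
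\[
\Ad(u_\beta(t))v_\alpha=\sum_{i=0}^3\pm t^iv_{\alpha+i\beta}.
\]
So $\fg_\chi$ is generated by a lowest-weight vector, and is therefore a Weyl module. Thus $E(\fg_\chi)\cong D^3W\otimes\cN$ for a line bundle $\cN$, where $D^jW$ is the bundle of symmetric tensors in $W^{\otimes j}$.

The rank-$3$ bundle $D^2W$ is semistable. Indeed, a line subbundle $\cM$ gives a nonzero map $W^*\otimes\cM\to W$, so $\deg\cM\le2\mu(W)$. Since $p$ is odd, $D^2W$ is self-dual up to a twist, and this gives the corresponding bound for quotient line bundles.

Finally, $D^3W$ is contained in $W\otimes D^2W$. Our section thus gives a nonzero map $W^*\to D^2W\otimes\cN$ of semistable bundles. Hence $3\mu(W)+\deg\cN\ge0$, and this number is the slope of $E(\fg_\chi)$. That is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:vanishing}}\label{sec:proof1}

\begin{restateone}
If $p$ is not a torsion prime for $G$, or if $g\le1$, then Conjecture \ref{conj:behrend} holds for every form of $G$ over $X$.
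\end{restateone}

\begin{proof}
A connected, finite, \'etale cover of a curve of genus at most $1$ has genus at most $1$. By Lemma \ref{lem:witness}(\ref{wit:from}), it is therefore enough to show that an adjoint, simple group $G$ has no witness under either hypothesis.

Suppose that $p$ is not a torsion prime for $G$. In types $\mathsf A$ and $\mathsf C$ we apply Lemma \ref{lem:AC}, and in type $\mathsf G_2$ we apply Lemma \ref{lem:G2}. In all other types $p$ is good, and Proposition \ref{prop:vanishing} applies.

Suppose that $g\le1$, and let $E$ be a semistable $L$-bundle. Then all Frobenius pullbacks of $E$ are semistable. For $g=1$ this is a theorem of Sun \cite{Su}. For $g=0$ it holds because $E$ comes from a $T$-bundle whose slope is central in $L$. By \cite[Theorem 3.23]{RR}, it follows that $E(V)$ is semistable whenever $Z_L$ acts on $V$ through a single character. So a bundle $E(\fg_\chi)$ of negative slope has no nonzero section.
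\end{proof}

\section{Trilinear forms and pinned actions}\label{sec:forms}

In this section $g\ge2$, and $p$ is $2$, $3$, or $5$.

\subsection{Three trilinear forms}\label{subsec:forms}

For each of these primes we define a bundle $W$, a line bundle $\cM$, and a map $\varphi\colon W\to\cM$.

For $p=2$, the bundle $\cB$ has rank $1$. Put
\[
W=F_*\cO\otimes F_*\cO\otimes F_*\cO,\qquad\cM=\cB,\qquad\varphi(f_1\otimes f_2\otimes f_3)=d(f_1f_2f_3).
\]

For $p=3$, put
\[
W=F_*\cO\otimes F_*\cO\otimes\cB,\qquad\cM=\omega,\qquad\varphi(f_1\otimes f_2\otimes\eta)=\Car(f_1f_2\eta).
\]

For $p=5$, choose a line bundle $\cA$ and an isomorphism $\omega\otimes\cA^{\otimes2}\cong\cO$. For a local generator $a$ of $\cA$, consider the Wronskian
\[
w(f_1a,f_2a)=(f_1\,df_2-f_2\,df_1)\otimes a^{\otimes2}.
\]
Multiplying $f_1$ and $f_2$ by a unit $u$ multiplies $f_1\,df_2-f_2\,df_1$ by $u^2$, so $w$ does not depend on $a$. It is alternating, and bilinear over $p$th powers. Thus it is an $\cO$-linear map $\bigwedge^2F_*\cA\to F_*\cO$. Put
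\[
W=\textstyle\bigwedge^2(F_*\cA)\otimes\cB,\qquad\cM=\omega,\qquad\varphi((a_1\wedge a_2)\otimes\eta)=\Car(w(a_1,a_2)\eta).
\]

\begin{lem}\label{lem:forms}
In each case, $\varphi$ is a nonzero section of the bundle $W^*\otimes\cM$, and that bundle has slope $-(g-1)/p$. The section is invariant under all permutations of the factors $F_*\cO$.
\end{lem}

\begin{proof}
Linearity follows from that of $d$, $w$, and $\Car$, and invariance is clear from the formulas.

To see that $\varphi$ is nonzero, we work over $K=k(X)$, with a separating element $t$. For $p=2$ we have $\varphi(t\otimes1\otimes1)=dt$. For $p=3$, the products $f_1f_2\eta$ run through all rational differentials, and $\Car$ is nonzero.

For $p=5$, let $a$ be a nonzero rational section of $\cA$, and put $h=dt\otimes a^{\otimes2}\in K^\times$. Then $w(a,t^{i+1}a)=(i+1)t^ih$, and $t^j\,dt$ is exact, for $0\le i,j\le3$. The products $(i+1)t^{i+j}h\,dt$ span $K\,dt$ over $K^5$, so $\Car$ is nonzero on one of them.

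By \eqref{eq:slope}, the slope of $F_*\cO$ is $(p-1)(g-1)/p$. For $p=5$ we have $\deg\cA=1-g$, so the slope of $F_*\cA$ is $3(g-1)/5$. The slope of $W^*\otimes\cM$ is therefore $g-1$ times
\[
1-3\cdot\tfrac12=-\tfrac12,\qquad2-2\cdot\tfrac23-1=-\tfrac13,\qquad2-2\cdot\tfrac35-1=-\tfrac15,
\]
for $p=2$, $3$, and $5$ respectively.
\end{proof}

\subsection{The simply laced groups}\label{subsec:laced}

Let $\Gt$ be the pinned, adjoint group given by the table below, with maximal torus $\Tt$ and Lie algebra $\fgt$. Let $\alpha$ be the indicated simple root, in Bourbaki's numbering, and let $\varpi$ be its fundamental coweight. Put $\Lt=C_{\Gt}(\varpi)$. The table also defines a group $\Ht$ and an $\Ht$-module $U$. In it, $V_n$ is the defining representation of the corresponding factor $\GL_n$, and $V_1$ is that of $\Gm$.
\[
\begin{array}{c|c|c|c|c}
p&\Gt&\alpha&\Ht&U\\\hline
2&\mathsf D_4&\alpha_2&\GL_2\times\GL_2\times\GL_2\times\Gm&(V_2\boxtimes V_2\boxtimes V_2)^*\boxtimes V_1\\
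3&\mathsf E_6&\alpha_4&\GL_3\times\GL_3\times\GL_2\times\Gm&(V_3\boxtimes V_3\boxtimes V_2)^*\boxtimes V_1\\
5&\mathsf E_8&\alpha_5&\GL_5\times\GL_4\times\Gm&(\bigwedge^2V_5\boxtimes V_4)^*\boxtimes V_1
\end{array}
\]

Let $\Gamma_0$ be the group of pinned automorphisms of $\Gt$. It is the symmetric group $S_3$, the group $\Z/2$, or trivial, respectively, and it fixes $\alpha$. It acts on $\Ht$ and on $U$ by permuting the isomorphic factors.

\begin{lem}\label{lem:module}
There are a $\Gamma_0$-equivariant central quotient $\Ht\to\Lt$ and a $\Gamma_0$-equivariant isomorphism of $\Ht$-modules $U\cong\fgt(\varpi,-1)$.
\end{lem}

\begin{proof}
Deleting $\alpha$ from the Dynkin diagram leaves the diagram of $\Ht$. The root $-\alpha$ pairs to $1$ with the coroots of the neighbors of $\alpha$, and to $0$ with the other simple coroots of $\Lt$. Each neighbor is an end node of its component, except that in type $\mathsf E_8$ the neighbor $\alpha_4$ is an interior node of $\mathsf A_4$. We can therefore identify the diagrams of $\Lt$ and $\Ht$, compatibly with $\Gamma_0$, so that $-\alpha$ and the highest weight of $U$ have the same pairings with the simple coroots.

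The simple roots form a basis of $\bX^*(\Tt)$. Send those of $\Lt$ to the corresponding roots of $\Ht$, and send $-\alpha$ to the highest weight of $U$. This defines a map of character lattices that is $\Gamma_0$-equivariant and is a morphism of root data. It is injective, because $\Gm$ acts nontrivially on $U$. By \cite[II.1.13--1.15]{Ja}, it comes from a unique central quotient $\Ht\to\Lt$ that respects the pinnings. Uniqueness makes this quotient equivariant.

The module $U$ is minuscule, hence simple, and $\fgt(\varpi,-1)$ has the same highest weight. Both have dimension $8$, $18$, or $40$, respectively, so they are isomorphic. An isomorphism is unique up to a scalar, and $\Gamma_0$ fixes the highest-weight vectors on both sides. So it is equivariant.
\end{proof}

\subsection{Passage to fixed points}

Proposition \ref{prop:witness} treats each simply laced group together with its foldings.

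\begin{prop}\label{prop:witness}
The adjoint groups of the following types have witnesses over $X$: types $\mathsf D_4$, $\mathsf B_3$, and $\mathsf G_2$ if $p=2$; types $\mathsf E_6$ and $\mathsf F_4$ if $p=3$; and type $\mathsf E_8$ if $p=5$.
\end{prop}

\begin{proof}
Let $\Gamma$ be a subgroup of $\Gamma_0$, and put $G=(\Gt^\Gamma)^\circ$. The group $\Gt$ is adjoint and has no factor of type $\mathsf A_{2n}$. So \cite[Theorem 1(1, 2)]{ALS} shows that $G$ is smooth and reductive, even if $p$ divides the order of $\Gamma$. In particular, $\fg=\fgt^\Gamma$.

Since the action is pinned, the simple roots of $G$ are the restrictions of those of $\Gt$ \cite[\S8]{St1}. For $\Gt$ of type $\mathsf D_4$ and $\Gamma$ of order $1$, $2$, or $6$, the group $G$ has type $\mathsf D_4$, $\mathsf B_3$, or $\mathsf G_2$. For $\Gt$ of type $\mathsf E_6$ and $\Gamma$ of order $1$ or $2$, it has type $\mathsf E_6$ or $\mathsf F_4$. Together with $\mathsf E_8$, these are the six types in the statement. By Lemma \ref{lem:enlarge}(\ref{enl:ad}), it suffices to find a witness for $G$.

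The cocharacter $\varpi$ is fixed by $\Gamma$, so it is a cocharacter of $G$. Put $L=C_G(\varpi)=(\Lt^\Gamma)^\circ$. This is the standard Levi subgroup that omits a single simple root, namely the restriction $\bar\alpha$ of $\alpha$. The group $H=\Ht^\Gamma$ is the product of $\Gm$ with one general linear group for each $\Gamma$-orbit of general linear factors of $\Ht$. By \cite[Corollary 4.1.2]{ALS}, the central quotient $\Ht\to\Lt$ restricts to a central quotient $H\to L$. By Lemma \ref{lem:module}, there is an isomorphism of $H$-modules
\[
\fg(\varpi,-1)=\fgt(\varpi,-1)^\Gamma\cong U^\Gamma.
\]

Consider the $\Ht$-bundle given by the tuple
\[
(F_*\cO,F_*\cO,F_*\cO,\cB),\qquad(F_*\cO,F_*\cO,\cB,\omega),\qquad\text{or}\qquad(F_*\cA,\cB,\omega),
\]
according as $p$ is $2$, $3$, or $5$. The entries permuted by $\Gamma$ are equal, so this bundle is induced from an $H$-bundle $E_H$. Every entry is semistable by \S\ref{subsec:frob}, so $E_H$ is semistable. By (\ref{F:central}), so is the induced $L$-bundle $E$.

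By construction, $E_H(U)=W^*\otimes\cM$. By Lemma \ref{lem:forms}, $\varphi$ is a nonzero section of the subbundle $E_H(U^\Gamma)=E(\fg(\varpi,-1))$, which is a direct summand of $E(\fu_L^-)$.

It remains to check the slope. The torus $Z_H$ acts on $U$ through a single character, so $E_H(U^\Gamma)$ and $E_H(U)$ have the same slope, which is $-(g-1)/p$. The torus $Z_L$ acts on $\fg(\varpi,-1)$ through $-\bar\alpha$. Hence
\[
\langle\bar\alpha,\mu(E)\rangle=\frac{g-1}p>0,
\]
and $(L,E)$ is a witness.
\end{proof}

\section{Proof of Theorem \ref{thm:failure}}\label{sec:proof2}

\begin{restatetwo}
Suppose that $p$ is a torsion prime for $G$ and that $g\ge2$.
\begin{enumerate}[label=(\arabic*)]
\item Conjecture \ref{conj:behrend} fails for the twist of $G$ by some $G\ad$-bundle on $X$.
\item It fails for the twist of $G$ by some $G$-bundle on a finite, separable cover of $X$.
\end{enumerate}
\end{restatetwo}

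\begin{proof}
The table in \S\ref{subsec:groups} shows that the Dynkin diagram of $G$ contains one of the diagrams listed for $p$ in Proposition \ref{prop:witness}. Indeed, $\mathsf B_n$ with $n\ge3$ and $\mathsf F_4$ contain $\mathsf B_3$; the diagrams $\mathsf D_n$ with $n\ge4$ and $\mathsf E_n$ contain $\mathsf D_4$; and $\mathsf E_7$ and $\mathsf E_8$ contain $\mathsf E_6$. By Lemma \ref{lem:enlarge}(\ref{enl:levi}), $G\ad$ has a witness over $X$. Now Lemma \ref{lem:witness}(\ref{wit:to}) gives (\ref{fail:form}).

The obstruction to lifting a $G\ad$-bundle to a $G$-bundle lies in the flat cohomology group $H^2(X,Z(G))$. The center $Z(G)$ is a product of a torus and groups $\mu_n$. We have $H^2(X,\Gm)=0$, and $H^2(X,\mu_n)=\Pic(X)/n$ is identified with $\Z/n$ by the degree. So the obstruction dies on any cover whose degree is divisible by all the integers $n$ that occur. Choose such a cover to be separable. By (\ref{F:pullback}), the conjecture still fails there. This gives (\ref{fail:bundle}).
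\end{proof}

\section{Proof of Theorem \ref{thm:rational}}\label{sec:proof3}

The last step is to turn a nonzero section into a failure of descent. As in the examples of \cite[\S8]{ALS}, the subgroup in question will become rational only after a $p$th root is adjoined.

\begin{restatethree}
The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item The prime $p$ is not a torsion prime for $G$, or $g\le1$.
\item Conjecture \ref{conj:behrend} holds for every form of $G$ over $X$.
\item For every field extension $k'/k$ and every form $\cG$ of $G$ over $X_{k'}$, the canonical parabolic subgroup of $\cG$ over an algebraic closure of $k'$ is defined over $k'$.
\end{enumerate}
\end{restatethree}

\begin{proof}
Theorems \ref{thm:vanishing} and \ref{thm:failure} show that (\ref{rat:prime}) and (\ref{rat:conj}) are equivalent.

Assume (\ref{rat:prime}), and let $k'$ and $\cG$ be as in (\ref{rat:descent}). We use the standard argument for which the conjecture was made. Parabolic subgroups of $\cG$ are sections of a smooth, projective $X_{k'}$-scheme, so they are parametrized by a $k'$-scheme $Y$, locally of finite type. The canonical parabolic subgroup $\cP$ is a geometric point of $Y$. The tangent space there is $H^0(\Lie\cG/\Lie\cP)$, which vanishes by Theorem \ref{thm:vanishing} applied over an algebraic closure of $k'$. So $\cP$ lies in an open subscheme of $Y$ that is \'etale over $k'$, and is defined over a separable closure of $k'$. It is Galois invariant by uniqueness, hence defined over $k'$. This gives (\ref{rat:descent}).

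Now assume that (\ref{rat:prime}) fails. The proof of Theorem \ref{thm:failure} gives a witness $(L,E)$ for $G\ad$. Let $\cG$ and $\cP$ be as in Lemma \ref{lem:witness}(\ref{wit:to}), and let $s$ be a nonzero section of $E(\fu_L^-)\subset\Lie\cG$. The $p$-power map preserves $\fu_L^-$, is $L$-equivariant, and is nilpotent there. Replacing $s$ by its last nonzero iterate under this map, we arrange that $s^{[p]}=0$. Then there is a homomorphism $\iota$ from the infinitesimal group scheme $\alpha_{p,X}$ to $\cG$ whose derivative sends $1$ to $s$ \cite[II, \S7, no.~3]{DG}.

Put $k'=k(t)$ and $k''=k(y)$, where $y^p=t$. Then $\Spec k''$ is an $\alpha_p$-torsor over $k'$. Let $\alpha_p$ act on $\cG$ by conjugation through $\iota$, and let $\cG'$ be the twist of $\cG_{k'}$ by this torsor. It is a form of $G$ over $X_{k'}$, and $\cG'_{k''}$ is identified with $\cG_{k''}$. By (\ref{F:pullback}), the canonical parabolic subgroup of $\cG'$ over an algebraic closure is the base change of $\cP_{k''}$.

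The descent datum that defines $\cG'$ lives over
\[
R=k''\otimes_{k'}k''=k''[\epsilon]/(\epsilon^p),\qquad\epsilon=y\otimes1-1\otimes y.
\]
It is conjugation by $\iota(\pm\epsilon)\in\cG(X_R)$, with the sign depending on conventions. If $\cP_{k''}$ descended to a subgroup of $\cG'$, then this element would normalize $\cP_R$. It would then lie in $\cP(X_R)$, since parabolic subgroups are their own normalizers. Reducing modulo $\epsilon^2$ would show that $s$ is a section of $\Lie\cP$. But $s$ is a nonzero section of the complement $E(\fu_L^-)$. So (\ref{rat:descent}) fails.
\end{proof}

\end{document}
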